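\documentclass{amsart}

\usepackage{amssymb}

\title[Independence of $\ell$ for sheaves on $\mathrm{Bun}_G$]
{Independence of $\ell$ for the category of sheaves on $\mathrm{Bun}_G$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\bQ{\mathbf Q}
\newcommand\bZ{\mathbf Z}
\newcommand\bP{\mathbf P}
\newcommand\Ga{\mathbf G_a}
\newcommand\Gm{\mathbf G_m}
\newcommand\Qb{\overline{\mathbf Q}}
\newcommand\Ql{\overline{\mathbf Q}_{\ell}}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
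\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\sE{\mathsf E}
\newcommand\fs{\mathfrak s}
\newcommand\fX{\mathfrak X}
\newcommand\hG{\widehat G}
\newcommand\hT{\widehat T}
\newcommand\one{\mathbf 1}
\newcommand\ad{\mathrm{ad}}
\newcommand\gr{\mathrm{gr}}
\newcommand\lis{\mathrm{lis}}
\newcommand\mot{\mathrm{mot}}
\newcommand\num{\mathrm{num}}
\newcommand\WD{\mathrm{WD}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Gys}{Gys}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Perf}{Perf}
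\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
For every reductive group $G$ over a $p$-adic field, we prove that the category of $\Ql$-sheaves on $\Bun_G$, with its Hecke operators and spectral action, is independent of $\ell\neq p$. It follows that the categorical local Langlands conjecture over $\Ql$ holds for all $\ell$ if it holds for one, and that each cohomology group of a moduli space of local shtukas is independent of $\ell$, including the action of the Weil-Deligne group.
\end{abstract}

\maketitle

\section{Introduction}
We show that the $\ell$-adic theory of Fargues-Scholze \cite{FS}, with coefficients of characteristic $0$, does not depend on $\ell$. We begin with what this means for cohomology groups. The main result is Theorem \ref{main}, which concerns the whole category of sheaves.

Let $F$ be a finite extension of $\bQ_p$ with residue field $\mathbf F_q$, and put $k=\overline{\mathbf F}_q$. Let $\Qb\subset \mathbf C$ be the field of algebraic numbers; we use the positive root $q^{1/2}$. Let $G$ be a connected reductive group over $F$, let $b\in B(G)$, and let $\mu$ be a conjugacy class of cocharacters with reflex field $E$. For an open compact subgroup $K\subset G(F)$, write $R\Gamma_c(\Sht_{(G,b,\mu),K},\Ql)$ for the geometric compactly supported cohomology of the moduli space of local shtukas, with coefficients in the intersection complex. If $\mu$ is minuscule, this is the cohomology of a local Shimura variety. We regard the action of $W_E$ as an action of the Weil-Deligne group $\WD_E=\Ga\rtimes W_E$.

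\begin{thm}\label{cohomology}
For each $i$ there is a representation $H^i$ of $G(F)\times J_b(F)\times \WD_E$ over $\Qb$ such that
\[
\varinjlim_K H^i_c(\Sht_{(G,b,\mu),K},\Ql)\cong H^i\otimes_{\Qb}\Ql
\]
for every $\ell\neq p$ and every embedding $\Qb\to\Ql$. For every $K$ and every smooth $\Qb$-representation $\rho$ of $J_b(F)$, the Weil-Deligne representation
\[
\Ext^i_{J_b(F)}(R\Gamma_c(\Sht_{(G,b,\mu),K},\Ql),\rho\otimes\Ql)
\]
is independent of $\ell$ in the same sense.
\end{thm}

For irreducible $\rho$, Koshikawa's Eichler-Shimura relations \cite{Kos} restrict the constituents of these Ext groups in terms of the $L$-parameter of $\rho$, and Scholze \cite{Sch} proved that this parameter is independent of $\ell$. These results do not control multiplicities, degrees, or the monodromy operator. Trace formulas, as in \cite{Mieda} and \cite{HKW}, give information on alternating sums only.

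Write $i_b\colon \Bun_G^b\to\Bun_G$ for the strata, and $T_V$ for the Hecke operator attached to a representation $V$ of $(\hG\rtimes W_E)^I$, for any finite extension $E$ of $F$ and any finite set $I$. Theorem \ref{cohomology} follows from the next result.

\begin{thm}\label{main}
There is a compactly generated $\Qb$-linear stable $\infty$-category $\cD(\Bun_G,\Qb)$, with functors $i_{b!}$ and $i_b^*$ from and to $\cD(J_b(F),\Qb)$ and with Hecke operators
\[
T_V\colon \cD(\Bun_G,\Qb)\to \cD(\Bun_G,\Qb)\otimes\cD(\Rep \WD_E^I),
\]
which has the following property. For every $\ell\neq p$ and every embedding $\Qb\to\Ql$, there is an equivalence
\[
\cD(\Bun_G,\Qb)\otimes_{\Qb}\Ql\cong \cD_{\lis}(\Bun_G,\Ql)
\]
compatible with all $i_{b!}$ and $i_b^*$, with the Hecke operators and their Weil-Deligne actions, and with the spectral action.
\end{thm}

\begin{cor}\label{conjecture}
Let $G$ be quasi-split, with a Whittaker datum defined over $\Qb$. If the categorical local Langlands conjecture \cite[X.1.4]{FS} holds over $\Ql$ for one $\ell\neq p$ and one embedding $\Qb\to\Ql$, then it holds for all of them.
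\end{cor}

Scholze \cite{Sch} constructed a category $\cD_{\mot}(\Bun_G)$, linear over the category $\cD_{\mot}(k)$ of motives over $k$, whose $\ell$-adic realizations are the categories above. This alone does not give Theorem \ref{main}. The rank of a map of motives over $k$ is not known to be independent of $\ell$, and neither are the Betti numbers of a general variety over $k$. The theorem would follow if homological and numerical equivalence agreed. We prove that they agree for the motives which occur on $\Bun_G$, by determining how the Galois group of \emph{numerical} motives acts on them.

Let $\Gamma$ be the identity component of the Tannakian group of numerical motives over $k$ modulo Tate twists. It is a connected pro-reductive group over $\Qb$. There is a realization $\cD_{\mot}(k)\to\cD(\Rep\Gamma)$, and we let $\cD(\Bun_G)$ be the corresponding base change of $\cD_{\mot}(\Bun_G)$. Forgetting the action of $\Gamma$ gives the category $\cD(\Bun_G,\Qb)$ of Theorem \ref{main}.

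By a \emph{component} $\fs$ we mean an element $b\in B(G)$ together with a Bernstein component of $J_b(F)$. For $A\in\cD(\Bun_G)$, let $A_{\fs}$ be the summand of $i_b^*A$ in $\fs$. It is a complex of representations of $J_b(F)\times\Gamma$. Put $\fX=X^*(\Gamma)\otimes\bQ$. A complex has \emph{type} $\lambda\in\fX$ if $\Gamma$ acts on it through $\lambda$; for $\lambda\notin X^*(\Gamma)$ this means that it is zero. Let $i_{b\sharp}$ be the left adjoint of $i_b^*$.

\begin{thm}\label{types}
There is a function $\chi$ from the set of components to $\fX$ with the following property. If $\rho$ is a smooth $\Qb$-representation of $J_b(F)$ in the component $\fs$, then
\[
(T_Vi_{b!}\rho)_{\fs'}\quad\text{and}\quad (i_{b\sharp}\rho)_{\fs'}
\]
have type $\chi(\fs)-\chi(\fs')$, for every $V\in\Rep\hG$ and every component $\fs'$.
\end{thm}

The proof has two parts. For cuspidal sheaves, we use a Chern class on the Hecke stack which fails to commute with a second Hecke operator. The failure is a Casimir operator times the class of the diagonal (Section \ref{commutation}). Taking traces, we find that only finitely many motives occur, and this forces $\Gamma$ to act by characters (Section \ref{supercuspidal}). The other sheaves are reached by Eisenstein series, for which we prove a form of the geometric lemma on the Fargues-Fontaine curve (Section \ref{eisenstein}).

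Commutators of Hecke operators with cohomology classes are used over global function fields in \cite{LW}. The notion of cuspidal sheaf is that of \cite{HHS}. Our geometric lemma adapts the description of Zastava spaces in \cite{BFGM} and the gallery argument of \cite{Deodhar}, which is applied to motives in \cite{CHS}. The comparison of homological and numerical motives in Section \ref{descent} is in the spirit of \cite{AK}.

\begin{rem}
No conjecture on algebraic cycles is used. The equivalence in Theorem \ref{main} is not canonical, since it depends on an isomorphism between two fibre functors. We make no claim about integral or mod $\ell$ coefficients.
\end{rem}

\section{Motivic sheaves}\label{motivic}
We fix our coefficients and recall what we need from \cite{Sch}.

Let $\cM_{\num}$ be the category of $\Qb$-linear numerical motives over $k$, with two modifications. Correspondences of all degrees are allowed as morphisms, so that the Tate twist becomes trivial. The commutativity constraint is changed by the usual sign, which is possible because the K\"unneth projectors are algebraic \cite{KM}. By \cite{Jannsen}, $\cM_{\num}$ is a semisimple Tannakian category. Choose a fibre functor, write $\cM_{\num}=\Rep\cG$, and put $\Gamma=\cG^\circ$. Define the $\Ql$-linear category $\cM_\ell$ in the same way, using $\ell$-adic homological equivalence and a trivialization of $\Ql(1)$.

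The weight complex functor \cite{Bondarko, Sosnilo, Aoki} gives symmetric monoidal functors from $\cD_{\mot}(k)$ to $\Ind K^b(\cM_\ell)$ and to $\cD(\Rep\cG)$. They send the cohomology of a smooth projective variety $X$ to $\bigoplus_i h^i(X)[-i]$. Let $\cA$ be one of these two categories, or one of $\cD(\Rep\Gamma)$, $\cD(\Qb)$, $\cD(\Ql)$. For a small v-stack $Y$ over $k$, put
\[
\cD(Y,\cA)=\cD_{\mot}(Y)\otimes_{\cD_{\mot}(k)}\cA,\qquad \cD(Y)=\cD(Y,\cD(\Rep\Gamma)).
\]
Each $\cA$ is generated by the image of the rigid category $\cD_{\mot}(k)$, so it is the category of modules over a commutative algebra there. Thus $\cD(Y,\cA)$ inherits from \cite{Berk} the functors $\otimes$, $f^*$, $f_!$, with base change, the projection formula, excision and descent. Vanishing can be tested at geometric points.

We use the following results, which are the motivic versions of results of \cite{FS}.
\begin{enumerate}
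\item[(M1)] \cite[2.6, 3.1]{Sch} One has $\cD(\Bun_G^b,\cA)=\cD(J_b(F))\otimes\cA$. The left adjoint of $i_b^*$ is $i_{b\sharp}=\pi_{b\sharp}q_b^*$, where $\pi_b$ and $q_b$ are the maps from the smooth chart at $b$ to $\Bun_G$ and to $*/J_b(F)$. The category $\cD(\Bun_G,\cA)$ is compactly generated, and an object is compact if and only if its stalks are compact and almost all zero. The dualizing complex of $\Bun_G$ is trivial.
\item[(M2)] \cite[2.2, 2.8, \S4]{Sch} The stack $\Div^1_E$ is proper and cohomologically smooth, and $\cD(\Div^1_E,\cA)=\cA\otimes\cD(\Rep\WD_E)$. For $Y=*$ or $\Bun_G$, the category $\cD(Y,\cA)\otimes\cD(\Rep\WD_E^I)$ is a full subcategory of $\cD(Y\times(\Div^1_E)^I,\cA)$.
\item[(M3)] \cite[\S5]{Sch} There are Satake sheaves $\cS_V$ on the local Hecke stacks, with $\End(\cS_V)=\End(V)$. They are universally locally acyclic over the legs, have mixed Tate stalks, and are compatible with convolution, fusion and constant terms.
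\item[(M4)] \cite[\S6]{Sch} The Hecke operators take values in the subcategory of (M2). For the $\ell$-adic realization $\cA=\cD(\Ql)$, one obtains $\cD_{\lis}(\Bun_G,\Ql)$ with its Hecke operators and spectral action; see also \cite[\S4]{HM}.
\end{enumerate}
From now on, $(1)$ denotes the twist by the cyclotomic character of $\WD_E$. The dualizing complex of $\Div^1_E$ is $\one(1)[2]$. Fix a finite Galois extension $F'$ of $F$ which splits $G$. Taking $E=F'$ and forgetting the Weil-Deligne action, we get an action of $\Rep\hG$ on $\cD(\Bun_G,\cA)$. It preserves compact objects and is also denoted by $T_V$.

\begin{lem}\label{picard}
Let $\cE$ be the vector bundle attached to an isocrystal, and let $\cP(\cE)$ be the Picard stack of $\cE$-torsors. If $r\colon Y'\to Y$ is a $\cP(\cE)$-torsor, then $r$ is cohomologically smooth, and $r^!\one$ and $r_!\one$ are shifts of $\one$. The same holds equivariantly for the automorphism group of the isocrystal, up to a twist by $|\det|^{\pm1}$.
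\end{lem}

\begin{proof}
The stack $\cP(\cE)$ is a product of negative Banach-Colmez spaces and of classifying stacks of $F$ and of positive Banach-Colmez spaces. The exact sequences in the proof of \cite[2.3]{Sch} build these from open discs, affine lines and $*/F$. So $\cP(\cE)$ is smooth, has trivial homology, and its dualizing complex is a shifted Tate twist. In particular $r^*$ is fully faithful, and the assertions can be checked after pullback along $r$, where the torsor is trivial. The automorphism group acts by scalars in $\bZ[1/p]$. These can be computed with torsion coefficients, which is done in \cite[2.4]{HI}.
\end{proof}

If $Y$ lies over $(\Div^1_{F'})^I$, we call an object of $\cD(Y)$ \emph{Tate} if it belongs to the localizing subcategory generated by pullbacks of representations of $\WD_{F'}^I$ with trivial action of $\Gamma$. Let $U_I\subset(\Div^1_{F'})^I$ be the locus where the legs have distinct images in $\Div^1_F$.

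\begin{lem}\label{kernel}
Let $\cK$ be an object with bounded support on the local Hecke stack over $U_I$. Suppose that its restriction to each torus-fixed section of the affine Grassmannian is Tate. Then $\cK$ lies in the localizing subcategory generated by the $\cS_V\otimes\tau$ with $\tau$ Tate.
\end{lem}

\begin{proof}
By induction on the support and (M3), it suffices to show that $\cK$ is Tate on each Schubert cell of the Hecke stack. Up to a pro-unipotent group, such a cell is the classifying stack $BH$ of a split connected reductive group. Let $e\colon U_I\to BH$ be the standard cover. By descent, $\cK$ is a colimit of the objects $(e_\sharp\one)^{\otimes n}\otimes\cK$ with $n\geq1$, and $e_\sharp\one\otimes\cK=e_\sharp e^*\cK$. As $e^*\cK$ is Tate, we need only see that $e_\sharp\one$ is Tate. Now $e$ is a composite of $\Gm$-torsors, $\Ga$-torsors and a flag bundle. The claim follows from the Gysin sequence and the rational Leray-Hirsch theorem.
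\end{proof}

Finally, let $\Lambda$ be the cocharacter lattice of the maximal split torus quotient of $G$. There is a map $\Bun_G\to */\Lambda$. On a component of the Hecke stack, the two pullbacks of this $\Lambda$-torsor differ by a torsor coming from the leg. Hence tensoring with a representation of $\Lambda$ commutes with the action of $\Rep\hG$.

\begin{lem}\label{twist}
Let $\fs$ be a supercuspidal component on a basic stratum, and let $A$ be a nonzero complex of representations of $J_b(F)\times\Gamma$ in $\fs$. Then $A\otimes\Qb[\Lambda]$ has a direct summand $R\otimes S[n]$, where $R$ is a projective generator of $\fs$ and $S$ is an irreducible representation of $\Gamma$.
\end{lem}

\begin{proof}
Let $J^1$ be the kernel of $J_b(F)\to\Lambda$. Then $A\otimes\Qb[\Lambda]$ is a sum of copies of $\cInd_{J^1}^{J_b(F)}A|_{J^1}$. By Bernstein's theory \cite{Bernstein}, $A|_{J^1}$ is a sum of shifts of irreducible representations of $J^1\times\Gamma$, and each irreducible representation of $J^1$ occurring in it induces to a projective generator of $\fs$.
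\end{proof}

\section{A commutation relation}\label{commutation}
Put $\hG_{\ad}=\hG/Z(\hG)$, with maximal torus $\hT_{\ad}$. The character lattice of $\hT_{\ad}$ is the coroot lattice of $G$. Let $(\ ,\ )$ be the Weyl-invariant form on it for which the short coroots of each simple factor have square length $2$. For functions $f,f'$ on $\hT_{\ad}$, put $\{f,f'\}=(df,df')$, so that
\[
\{t^\lambda,t^\mu\}=(\lambda,\mu)\,t^{\lambda+\mu}.
\]

In this section $V$ and $W$ are representations of $\hG_{\ad}\rtimes\Gal(F'/F)$, with characters $\tr_V$ and $\tr_W$ on $\hT_{\ad}$. We place them at two legs $(x,y)\in(\Div^1_F)^2$, and the twist $(1)$ refers to $x$. Let $\Delta$ be the diagonal. By (M2), $\Delta^!\one\cong\one(-1)[-2]$. If $A$ is a sheaf on a stack over $(\Div^1_F)^2$ and $\Omega$ is an endomorphism of $\Delta^*A$, we get a map
\[
\Gys(\Omega)\colon A\to\Delta_*\Delta^*A\xrightarrow{\Omega}\Delta_*\Delta^*A\to A(1)[2].
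\]
This construction commutes with functors linear over $\cD((\Div^1_F)^2)$. For $A=\one$ and $\Omega=1$ it gives the class $[\Delta]$ of the diagonal.

Consider the subgroup $\Ga\times\bZ\subset\WD_F\times\WD_F$, where $\bZ$ is generated by a Frobenius lift in the second factor.

\begin{lem}\label{gysin}
The restriction $\delta\in H^2(\Ga\times\bZ,\Qb)$ of $[\Delta]$ is nonzero. Let $A$ be a complex of representations of $\Gamma\times\WD_F^2$ with finite dimensional total cohomology $\bigoplus_jH^j$, and let $\Omega$ be as above. Then the restriction of $\Gys(\Omega)$ to $\Ga$ is zero. Its restriction to $\Ga\times\bZ$ comes from an element $(\omega_j)\in\bigoplus_j\Ext^2(H^j,H^j)$ with
\[
\tr(g\omega_j)=\tr(g\Omega\mid H^j)\,\delta\qquad(g\in\Gamma(\Qb)).
\]
\end{lem}

\begin{proof}
By Poincar\'e duality, $[\Delta]$ has a nonzero K\"unneth component in the line $H^1(\WD_F,\Qb(1))\otimes H^1(\WD_F,\Qb)$. This line maps isomorphically to $H^2(\Ga\times\bZ,\Qb)$.

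The element $\Omega$ comes from $H^0(\Delta,\tau_{\leq0}(A^\vee\otimes A))$. The Gysin map is natural, so $\Gys(\Omega)$ comes from $H^2(\WD_F^2,\tau_{\leq0}(A^\vee\otimes A)(1))$. Now use that $\Ga$ and $\Ga\times\bZ$ have cohomological dimension $1$ and $2$. The formula follows from naturality with respect to $\tr(g\,\cdot)\colon\End(H^j)\to\Qb$.
\end{proof}

The sheaf $\cS_{V\boxtimes W}$ is the convolution of $\cS_V$ at $x$ and $\cS_W$ at $y$, in either order. A map $Y_V\colon\cS_V\to\cS_V(1)[2]$ therefore induces two maps
\[
Y',Y''\colon\cS_{V\boxtimes W}\to\cS_{V\boxtimes W}(1)[2],
\]
according to whether we modify first at $x$ or first at $y$.

\begin{prop}\label{casimir}
One can choose $Y_V$, on the local Hecke stack of $G_{\ad}$, so that for every $W$
\[
Y'-Y''=\Gys(\Omega),\qquad\tr(t\Omega\mid V\otimes W)=a\,\{\tr_V,\tr_W\}(t)\quad(t\in\hT_{\ad})
\]
for some $\Omega\in\End_{\hG}(V\otimes W)$ and a constant $a\neq0$.
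\end{prop}

\begin{proof}
We may assume that $G$ is adjoint. Let $\Gr^\circ$ be the neutral component of its affine Grassmannian over $\Div^1_{F'}$. It is paved by Iwahori orbits \cite[VI.5]{FS}, so the cohomology of $L^+G\backslash\Gr^\circ$ relative to $\Div^1_{F'}$ is as in the classical case. It is $\Qb$ in degree $0$, it vanishes in degree $1$, and in degree $2$ it has one copy of $\Qb(-1)$ for each Schubert curve. As $\WD_{F'}$ has cohomological dimension $2$, there is a class
\[
c\in H^2(L^+G\backslash\Gr^\circ,\Qb(1))
\]
of degree $1$ on each Schubert curve. After averaging over $\Gal(F'/F)$, it descends to $\Div^1_F$. Let $Y_V$ be the cup product with $c$.

Let $T$ be a split maximal torus over $F'$. At the fixed point $\lambda$, the class $c$ gives a class on $BT$. It has the form $c_0(\lambda)+c_1(\kappa(\lambda))$, where $c_0(\lambda)$ comes from the base and $\kappa(\lambda)\in X^*(T)\otimes\Qb$. We have $\kappa(0)=0$ by Weyl invariance. Pull $c$ back to the affine flag variety. For each simple affine reflection $s$, it has constant degree on the fibres of the corresponding $\bP^1$-fibration, namely $0$ if $s$ lies in the finite Weyl group and $1$ otherwise. The values of $\kappa$ at $w$ and $ws$ differ by this degree times the tangent character. This recursion determines $\kappa$, and it is the recursion for the basic line bundle on a classical affine Grassmannian. Hence $\kappa(\lambda)=\pm(\lambda,-)$, with a fixed sign.

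Away from $\Delta$ the two convolution stacks coincide, and so $Y'$ and $Y''$ are canonically homotopic. Thus $Y'-Y''$ is given by a map $\Delta^*\cS_{V\boxtimes W}\to\Delta^!\cS_{V\boxtimes W}(1)[2]$. By local acyclicity both sides are $\cS_{V\otimes W}$. This defines $\Omega$, and $Y'-Y''=\Gys(\Omega)$.

The construction of $\Omega$ is \'etale local near $\Delta$. In a neighbourhood of the diagonal of $(\Div^1_{F'})^2$, all the data agree with those for $G_{F'}$ over the field $F'$. To compute $\Omega$ we may therefore assume that $F'=F$.

Let $\Phi_\nu$ be the compactly supported cohomology of the semi-infinite orbit of total weight $\nu$, relative to $(\Div^1_F)^2$. Then $\Phi_\nu(\cS_{V\boxtimes W})$ lies in one even degree and has fibre $(V\otimes W)_\nu$. So
\begin{equation}\label{weighttrace}
\tr\Phi_\nu(Y')-\tr\Phi_\nu(Y'')=\tr(\Omega\mid(V\otimes W)_\nu)\,[\Delta].
\end{equation}
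In either convolution Grassmannian, the preimage of this orbit is stratified by twisted products of semi-infinite orbits of weights $\lambda$ at $x$ and $\mu$ at $y$, with $\lambda+\mu=\nu$. Cup product respects the resulting filtration, whose graded pieces have fibres $V_\lambda\otimes W_\mu$. Each stratum is an increasing union of iterated affine bundles over the base. Hence $c$ acts on the graded piece through its value at the fixed section.

For $Y'$, this is the value of $c$ on the modification at $x$ of the trivial $T$-bundle. For $Y''$, it is the value on the modification at $x$ of $\cO(\mu y)$. The difference is $\pm(\lambda,\mu)\,c_1(\cO(y)|_x)$. The canonical section of $\cO(y)|_x$ has a simple zero along $\Delta$ and no other zero. So $c_1(\cO(y)|_x)$ is a rational multiple of $[\Delta]$, and the multiple is nonzero, as one checks with torsion coefficients. Since $[\Delta]\neq0$, equation \eqref{weighttrace} gives
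\[
\tr(\Omega\mid(V\otimes W)_\nu)=a\sum_{\lambda+\mu=\nu}(\lambda,\mu)\dim V_\lambda\dim W_\mu .\qedhere
\]
\end{proof}

\section{Supercuspidal representations}\label{supercuspidal}
Let $\Sigma$ be a set of supercuspidal components on basic strata. We omit $i_{b!}$ from the notation. We call $\Sigma$ \emph{Hecke stable} if $(T_V\rho)_{\fs'}=0$ for all $V\in\Rep\hG$ whenever $\rho\in\fs\in\Sigma$ and $\fs'\notin\Sigma$.

\begin{prop}\label{rigid}
If $\Sigma$ is Hecke stable, there is a function $\chi\colon\Sigma\to\fX$ such that $(T_V\rho)_{\fs'}$ has type $\chi(\fs)-\chi(\fs')$ for all $\fs,\fs'\in\Sigma$, $\rho\in\fs$ and $V\in\Rep\hG$.
\end{prop}

We first remove the centre. Let $\Xi\subset G(F)$ be the lattice of values at a uniformizer of the $F$-rational central cocharacters. Let $\Pi$ be the set of irreducible representations in $\Sigma$ which are trivial on $\Xi$. They are projective and injective as representations of $J_b(F)/\Xi$. We replace $\Bun_G$ by the stack obtained by dividing all automorphism groups by $\Xi$. The Hecke operators and the maps of Proposition \ref{casimir} descend to it, since their kernels are equivariant for $L^+G_{\ad}$.

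For $\pi\in\Pi$ and any number of legs, we can now write
\[
T_V\pi=\bigoplus_{\pi'\in\Pi}\pi'\boxtimes\sE_V(\pi,\pi'),
\]
where $\sE_V(\pi,\pi')$ is a complex of representations of $\Gamma$ and of the Weil-Deligne groups. As $T_V\pi$ is compact, the sum is finite and each $\sE_V(\pi,\pi')$ has finite dimensional total cohomology. For two legs,
\begin{equation}\label{two}
\begin{split}
\sE_{V\boxtimes W}(\pi,\pi'')&\cong\bigoplus_{\pi'}\sE_V(\pi,\pi')\boxtimes\sE_W(\pi',\pi'')\\
&\cong\bigoplus_{\pi'}\sE_V(\pi',\pi'')\boxtimes\sE_W(\pi,\pi').
\end{split}
\end{equation}
Let $V$ and $W$ be as in Section \ref{commutation}. There are no higher Ext groups between members of $\Pi$, so $Y_V$ is given by maps $\sE_V(\pi,\pi')\to\sE_V(\pi,\pi')(1)[2]$. The map $Y'$ is $Y_V\boxtimes1$ in the first line of \eqref{two}, and $Y''$ is $Y_V\boxtimes1$ in the second.

Taking traces at this point would give a relation between Euler characteristics. The next lemma allows us to take traces without signs.

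\begin{lem}\label{formal}
After restriction to $\Gamma\times\Ga$, there is an isomorphism of $\sE_V(\pi,\pi')$ with the sum $\bigoplus_jH^j[-j]$ of its cohomology groups under which $Y_V$ is a sum of homomorphisms $H^j\to H^{j+2}$.
\end{lem}

\begin{proof}
Let $N$ be the monodromy operator. For representations of $\Gamma\times\Ga$, the group $\Ext^1$ is the cokernel of $[N,-]$ on $\Hom_\Gamma$, and higher Ext groups vanish. So the complex splits. Given a splitting, write $Y_V=\eta+\varepsilon$, where $\eta$ is the map on cohomology and $\varepsilon\in\bigoplus_j\Ext^1(H^j,H^{j+1})$. A change of splitting by $u\in\bigoplus_j\Ext^1(H^j,H^{j-1})$ changes $\varepsilon$ by $[u,\eta]$. Thus the obstruction is the class $\bar\varepsilon$ of $\varepsilon$ among the endomorphisms of degree $1$, modulo commutators with $N$ and with $\eta$. To show that $\bar\varepsilon=0$ we may forget $\Gamma$, which is reductive.

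Let $\cB$ be the semisimple category of finite sums of shifts of members of $\Pi$. We use graded morphisms and the Koszul sign rule. The category $\Rep\hG$ acts on $\cB$, and $N$ and $\eta$ are natural endomorphisms of the functor $T_V$. By Proposition \ref{casimir} and Lemma \ref{gysin}, $Y'=Y''$ after restriction to $\Ga$. So the commutativity isomorphism $T_WT_V\cong T_VT_W$ respects $N$, $\eta$ and $\bar\varepsilon$, for every $W$.

Put $U=V^\vee\otimes V$. Under the adjunction $\End(T_V\pi)=\Hom(\pi,T_U\pi)$, the commutators with $N$ and $\eta$ come from two natural endomorphisms of $T_U$, which commute with all $T_W$. Let $C$ be the quotient of $T_U$ by their images. As $\cB$ is semisimple, $\bar\varepsilon$ becomes a natural transformation $\mathrm{id}\to C$ of degree $1$ which commutes with all $T_W$.

The action of the symmetric group on $T_U^n=T_{U^{\otimes n}}$ descends to the quotient $C^n$. Since $\bar\varepsilon$ commutes with $T_U$, the transposition on $C^2\pi$ exchanges $C(\bar\varepsilon_\pi)$ and $\bar\varepsilon_{C\pi}$. Since $\bar\varepsilon$ is natural and odd, $\bar\varepsilon_{C\pi}\circ\bar\varepsilon_\pi=-C(\bar\varepsilon_\pi)\circ\bar\varepsilon_\pi$. Hence the composite
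\[
C^{n-1}(\bar\varepsilon_\pi)\circ\dots\circ C(\bar\varepsilon_\pi)\circ\bar\varepsilon_\pi\colon\pi\to C^n\pi
\]
lands in the alternating part. That part is a quotient of $T_{\wedge^nU}\pi$, which is zero for $n>\dim U$. If $\bar\varepsilon_\pi$ were nonzero, it would be split injective because $\pi$ is simple, and so would the composite. Therefore $\bar\varepsilon_\pi=0$.
\end{proof}

For $V\in\Rep\hG$, let $m_V(\pi,\pi')$ be the character of $\Gamma$ on $\bigoplus_jH^j(\sE_V(\pi,\pi'))$, taken \emph{without signs}. By \eqref{two}, $V\mapsto m_V$ extends to an algebra homomorphism $m$ from the class functions on $\hG$ to row-finite matrices over $\cO(\Gamma)$.

\begin{lem}\label{trace}
For $V$ and $W$ as in Section \ref{commutation}, we have $m(\{\tr_V,\tr_W\})=0$.
\end{lem}

\begin{proof}
Restrict $\sE=\sE_{V\boxtimes W}(\pi,\pi'')$ to $\Gamma\times\Ga\times\bZ$. Split each $\sE_V$ as in Lemma \ref{formal}. Split each $\sE_W$ in any way, using that $\bZ$ has cohomological dimension $1$. The two lines of \eqref{two} then give two splittings $\sE\cong\bigoplus_jH^j[-j]$. The maps $Y'$ and $Y''$ induce the same map $\eta$ on cohomology. We have $Y'=\eta$ in the first splitting and $Y''=\eta$ in the second.

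The splittings differ by $u=1+u_1+u_2$ with $u_i\in\bigoplus_j\Ext^i(H^j,H^{j-i})$. Proposition \ref{casimir} now reads $u\circ\Gys(\Omega)=u\eta-\eta u$. Comparing the components in $\Ext^2$ gives $(\omega_j)_j=[u_2,\eta]$, in the notation of Lemma \ref{gysin}. For $g\in\Gamma(\Qb)$, the trace of $gu_2\eta$ on $H^j$ equals the trace of $g\eta u_2$ on $H^{j+2}$. Summing over $j$ and using $\delta\neq0$, we get $\sum_j\tr(g\Omega\mid H^j)=0$.

Now $H^j=\bigoplus_{V'}\Hom_{\hG}(V',V\otimes W)\otimes H^j(\sE_{V'}(\pi,\pi''))$, where $V'$ runs over the irreducible representations of $\hG$, and $\Omega$ acts on the first factors. So the sum above is the value at $g$ of $m(f)(\pi,\pi'')$, where $f(t)=\tr(t\Omega\mid V\otimes W)$. We conclude by Proposition \ref{casimir}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
Let $\Theta$ be the semidirect product of the absolute Weyl group with $\Gal(F'/F)$. By Lemma \ref{trace}, $m$ kills $\{f,f'\}$ for all $\Theta$-invariant functions $f,f'$ on $\hT_{\ad}$. At a point $t$, the differentials of such functions span the invariants of the stabilizer $\Theta_t$ in the cotangent space. The form $(\ ,\ )$ is nondegenerate on these invariants. So a common zero $t$ of the $\{f,f'\}$ is an isolated fixed point of $\Theta_t$, and there are only finitely many such points. It follows that the matrices $m_V$, for $V\in\Rep\hG_{\ad}$, span a finite dimensional space.

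Fix $\pi$. Then only finitely many irreducible representations of $\Gamma$ occur in the $\sE_V(\pi,\pi)$ with $V\in\Rep\hG_{\ad}$. But $\sE_V(\pi,\pi)^{\otimes n}$ is a summand of $\sE_{V^{\otimes n}}(\pi,\pi)$ for all $n$. As $\Gamma$ is connected and reductive, it acts trivially on $\sE_V(\pi,\pi)$.

Next consider a cycle $\pi_0,\dots,\pi_r=\pi_0$ and irreducible $V_i\in\Rep\hG$ with $\sE_i=\sE_{V_i}(\pi_{i-1},\pi_i)\neq0$. The central character of $\bigotimes V_i$ is an element of $\pi_1(G)$. It vanishes in the Galois coinvariants, since the cycle returns to the same connected component of $\Bun_G$. So for some $n\geq1$ its $n$-th multiple comes from a character $z$ of $\hG$ which vanishes in the coinvariants of $X_*(Z(G)^\circ)$. The functor $T_z$ is translation by a geometrically trivial $Z(G)^\circ$-bundle, so $T_z\pi_0\cong\pi_0$. Thus $(\bigotimes\sE_i)^{\otimes n}$ is a summand of $\sE_V(\pi_0,\pi_0)$ for
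\[
V=\Bigl(\bigotimes V_i\Bigr)^{\otimes n}\otimes z^{-1}\in\Rep\hG_{\ad}.
\]
Hence the connected group $\Gamma$ acts trivially on $\bigotimes\sE_i$.

If $\sE_V(\pi,\pi')\neq0$, then $\sE_{V^\vee}(\pi',\pi)\neq0$ by adjunction. So for irreducible $V$ every nonzero $\sE_V(\pi,\pi')$ belongs to a cycle, and $\Gamma$ acts on it by a character. These characters add up to zero along cycles. We get a function $\chi\colon\Pi\to\fX$ such that $\sE_V(\pi,\pi')$ has type $\chi(\pi)-\chi(\pi')$.

The finite group of characters of $\Lambda/\Xi$ acts on $\Pi$ by twisting, compatibly with the $T_V$. Its orbits correspond to the components in $\Sigma$. After averaging, $\chi$ becomes a function on $\Sigma$. Return to $\Bun_G$. If $\pi\in\Pi$ lies in $\fs$, then $\pi\otimes\Qb[\Lambda]$ generates $\fs$ by Lemma \ref{twist}. The required property holds for this generator because $T_V(\pi\otimes\Qb[\Lambda])=T_V\pi\otimes\Qb[\Lambda]$. It therefore holds for all $\rho\in\fs$.
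\end{proof}

\section{Eisenstein series}\label{eisenstein}
In this section $G$ is quasi-split. Let $T$ be the centralizer of a maximal split torus. All parabolic and Levi subgroups are defined over $F$ and contain $T$. For $P=MU_P$, with maps $p\colon\Bun_P\to\Bun_G$ and $q\colon\Bun_P\to\Bun_M$, put
\[
\Eis_P=p_!q^*,\qquad\CT_P=q_!p^*,\qquad\langle A,B\rangle=R\Gamma_c(\Bun_G,A\otimes B).
\]
The functors $\Eis_P$ are transitive, and $\langle\Eis_PA,B\rangle=\langle A,\CT_PB\rangle$. We also have $\langle T_VA,B\rangle=\langle A,T_{V'}B\rangle$, where $\cS_{V'}$ is the transposed kernel.

The following facts come from the standard description of $\Bun_P$ over a basic stratum of $\Bun_M$ (see \cite{HI}), together with (M1) and Lemma \ref{picard}. They hold up to a shift and an unramified twist of $\rho$, which do not affect components or types.
\begin{enumerate}
\item[(E1)] Let $M$ be the centralizer of the Newton point of $b$, and let $b_M$ be the basic reduction of $b$. Then $i_{b!}\rho$ and $i_{b\sharp}\rho$ are the objects $\Eis_P(i_{b_M!}\rho)$ for two opposite parabolics $P$ with Levi subgroup $M$.
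\item[(E2)] If $b$ is basic and $\rho'$ is parabolically induced from a representation $\rho$ of a proper Levi subgroup of $J_b(F)$, then $i_{b!}\rho'=\Eis_P(i_{b_M!}\rho)$ for a proper $P$ and a basic $b_M$.
\item[(E3)] One has $\langle i_{b!}\rho,A\rangle=\rho\otimes^{\mathbf L}_{J_b(F)}i_b^*A$. So the vanishing and the type of $A_{\fs}$ are detected by pairing with the dual component $\fs^\vee$.
\end{enumerate}

\begin{lem}\label{hecke}
The object $T_V\Eis_P(A)$ has a finite filtration whose graded pieces are shifts of $\Eis_P(T_{V'}A)$, for summands $V'$ of $V|_{\widehat M}$.
\end{lem}

\begin{proof}
We argue as in \cite{BG}. The components of $\Gr_P$ stratify $\Gr_G$. On each stratum, a modification of a $G$-bundle with a $P$-reduction inherits a $P$-reduction. So the graded pieces are obtained by applying $p_!$ to a Hecke transform of $q^*A$ on $\Bun_P$. The Hecke stack of $P$ maps to the pullback to $\Bun_P$ of the Hecke stack of $M$. The $!$-pushforward of $\cS_V$ along this map is its constant term, which is $\cS_{V|_{\widehat M}}$ up to shifts and twists by (M3).
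\end{proof}

An object $A$ is \emph{cuspidal} if $\CT_PA=0$ for all $P\neq G$. A component $\fs$ is \emph{cuspidal} if $i_{b!}\rho$ is cuspidal for all $\rho\in\fs$. By (E3), this means that $(\Eis_PB)_{\fs^\vee}=0$ for all $P\neq G$ and all $B$.

\begin{lem}\label{cuspidal}
If $A$ is cuspidal and $A_{\fs}\neq0$, then $\fs$ is cuspidal. The cuspidal components are supercuspidal components on basic strata. They form a Hecke stable set, which is preserved by $\fs\mapsto\fs^\vee$.
\end{lem}

\begin{proof}
Let $A$ be cuspidal. By (E1)--(E3), $A_{\fs}=0$ unless $b$ is basic and $\fs$ is supercuspidal. So $A=\bigoplus i_{b!}A_{\fs}$, and each summand is cuspidal. It stays cuspidal after tensoring with $\Qb[\Lambda]$. By Lemma \ref{twist}, $\fs$ is cuspidal if $A_{\fs}\neq0$. By Lemma \ref{hecke}, $T_VA$ pairs trivially with all proper Eisenstein series, so it is cuspidal. This gives Hecke stability.

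The vanishing of $(\Eis_PB)_{\fs^\vee}$ can be tested on the generators $B=i_{b!}\cInd_K\one$, and with coefficients in numerical motives instead of $\Rep\Gamma$. These objects are defined over $\bQ$. Hence complex conjugation preserves the set of cuspidal components. A supercuspidal component contains a unitary representation, so its complex conjugate is its dual.
\end{proof}

Apply Proposition \ref{rigid} to the cuspidal components of every Levi subgroup $M$, including $G$. The possible collections of functions $\chi$ form a nonempty affine space over $\bQ$, on which the relative Weyl group acts by conjugation. By (E3), the condition on $\chi$ says that $\langle T_V\rho,\rho'\rangle$ has type $\chi(\fs)-\chi(\fs'^\vee)$ for $\rho\in\fs$ and $\rho'\in\fs'$. Transposing the kernel shows that $\fs\mapsto-\chi(\fs^\vee)$ also satisfies this condition. By averaging we may assume that
\begin{equation}\label{normalize}
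\chi(w\fs)=\chi(\fs),\qquad\chi(\fs^\vee)=-\chi(\fs).
\end{equation}
We say that a cuspidal object $A$ has \emph{weight} $\lambda$ if each nonzero $A_{\fs}$ has type $\lambda-\chi(\fs)$. Hecke operators and unramified twists preserve weights. If $A$ and $B$ have weights $\lambda$ and $\mu$ on the same $\Bun_M$, then $\langle A,B\rangle$ has type $\lambda+\mu$.

\begin{prop}\label{geometric}
Let $P=MU_P$ and $Q=LU_Q$ be parabolic subgroups. Let $A\in\cD(\Bun_M)$ and $B\in\cD(\Bun_L)$ be cuspidal of weights $\lambda$ and $\mu$. Then $\langle\Eis_PA,\Eis_QB\rangle$ has type $\lambda+\mu$.
\end{prop}

\begin{proof}
The pairing is $R\Gamma_c(Z,A\boxtimes B)$, where $Z=\Bun_P\times_{\Bun_G}\Bun_Q$ is the stack of maps from the curve to $P\backslash G/Q$. Having a given type is stable under colimits, extensions and summands. So we may stratify $Z$, exhaust it by open substacks, and pass to finite \'etale covers.

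\emph{Step 1: relative position.} Factoring through a closed substack of $P\backslash G/Q$ is a closed condition, since it amounts to the vanishing of a section of a vector bundle. So $Z$ has a finite stratification by the relative position at the generic point of the curve. As the curve is geometrically connected over $F$, this position is a Galois stable double coset. It is therefore $PwQ$ for some $w$ in the relative Weyl group. By \eqref{normalize} we may conjugate $Q$ and $B$ by $w$. It remains to treat the stratum $Z^\circ$ where the generic position is $PQ$.

Choose a cocharacter $\nu$ over $F$ with centralizer $M$ and with positive weights on $U_P$. Choose a representation $\mathsf V$ of $G$ and a vector $v_0$ such that $Q$ is the stabilizer of the line through $v_0$. Grade $\mathsf V$ by $\nu$, and let $i$ be the degree of $v_0$. Then $\overline{PQ}/Q$ lies in $\bP(\mathsf V_{\geq i})$. We claim that $PQ/Q$ is its open subset where the projection to $\mathsf V_i$ is nonzero. Indeed, on this irreducible open subset $x\mapsto\lim_{t\to0}\nu(t)x$ is a morphism to the fixed locus of $\nu$ in $G/Q$. So it lands in the component $M/(M\cap Q)$, whose attractor is $PQ/Q$.

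A point $(\cE_P,\cE_Q)$ of $Z^\circ$ gives a line subbundle $\cL\subset\cE_P\times^P\mathsf V_{\geq i}$, and a map $s\colon\cL\to\cE_M\times^M\mathsf V_i$ which is nonzero on each geometric fibre. The locus in $Z^\circ\times\Div^d$ where $s$ vanishes on the divisor is closed, and $\Div^d$ is proper. So the degree of the zero divisor of $s$ is upper semicontinuous. Over the stratum $Z^d$ where this degree is $d$, the locus maps isomorphically to $Z^d$, being proper and bijective on geometric points. Thus on $Z^d$ we have a divisor $D\in\Div^d$, and locally $s=fu$, where $f$ is an equation of $D$ and $u$ vanishes nowhere.

\emph{Step 2: description of $Z^d$.} Put $H=P\cap Q$. We form loop groups along $D$. Since $\nu(f)L^+P\,\nu(f)^{-1}\subset L^+P$, multiplying the local frames of $\cE_P$ by $\nu(f)^{-1}$ defines a modification $\cE_P'$. A generator $fu+v_{i+1}+v_{i+2}+\cdots$ of $\cL$ has coordinates
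\[
f^{i+1}(u+v_{i+1}+fv_{i+2}+\cdots)
\]
in the new frame. So the $Q$-reduction extends across $D$ to the $G$-bundle induced by $\cE'_P$, and it has position $PQ$ everywhere. This is a reduction $\cE_H$ of $\cE_P'$ to $H$.

Conversely, fix $D$ and $\cE_H$, with a frame along $D$. The modifications $\cE_P$ which give rise to $\cE_P'=\cE_H\times^HP$ are the points of the orbit $O=L^+P\cdot\nu(f)$. Such a point comes from a point of $Z^d$ with divisor $D$ exactly when $f^{i+1}v_0$ generates a subbundle of the corresponding lattice in $\mathsf V$. Let $O'\subset O\times_{\Gr_G}\Gr_Q$ be the locus defined by this condition. We have shown that $Z^d\to\Div^d\times\Bun_H$ is the twist of $O'$ by the universal $L^+H$-torsor. The bundle $\cE_M$ is the translate of $\cE_H\times^HM$ by the central modification $\nu(f)$. The bundle $\cE_L$ is the modification of $\cE_H\times^HL$ given by the map $O'\to\Gr_L$.

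Let $\cK$ be the $!$-pushforward of $\one$ along $O'\to\Gr_L$. It has bounded support and is $L^+H$-equivariant. We have $H=(P\cap U_Q)\rtimes(P\cap L)$, and the pro-unipotent group $L^+(P\cap U_Q)$ acts trivially on $\Gr_L$. So $\cK$ descends to $L^+(P\cap L)\backslash\Gr_L$. Let $\cK*B\in\cD(\Div^d\times\Bun_{P\cap L})$ be the transform of $B$ by this kernel. Let $A'$ be the pullback of $A$ along $(D,\cE_H)\mapsto\cE_M$, and let $r$ be the map $\Bun_H\to\Bun_{P\cap L}$. The projection formula gives
\begin{equation}\label{unfold}
R\Gamma_c(Z^d,A\boxtimes B)=R\Gamma_c(\Div^d\times\Bun_{P\cap L},\ r_!A'\otimes(\cK*B)).
\end{equation}

\emph{Step 3: reduction to $M=L$.} The map $H\to(M\cap Q)\times_{M\cap L}(P\cap L)$ is surjective with kernel $U_P\cap U_Q$. So a geometric fibre of $r$ maps to a geometric fibre of $\Bun_{M\cap Q}\to\Bun_{M\cap L}$. Filter $U_P\cap U_Q$ by the weights of a cocharacter defining $Q$. This writes the map as a composite of torsors under stacks $\cP(\cE)$. By Lemma \ref{picard}, each stalk of $r_!A'$ is a shift of a stalk of $\CT_{M\cap Q}A$. As $A$ is cuspidal, $R\Gamma_c(Z^\circ,A\boxtimes B)=0$ unless $M\subset Q$. By symmetry it also vanishes unless $L\subset P$. We may therefore assume that $M=L$, so that $P\cap L=M$.

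Now $A'$ is pulled back from $\Div^d\times\Bun_M$, where it is supported on basic strata. On these strata $r_!\one$ is a shifted unramified character, by Lemma \ref{picard}. Stratify $\Div^d$ by the multiplicities of the divisor. Each stratum has a finite \'etale cover by some $U_I$. Over $U_I$, translation by $\nu(f)$ is the Hecke operator of a character of $\widehat M^I$. So $r_!A'$ is the restriction of an object
\[
A''\in\cD(\Bun_M)\otimes\cD(\Rep\WD_{F'}^I)
\]
whose underlying object is cuspidal of weight $\lambda$.

\emph{Step 4: the kernel is Tate.} We check that $\cK|_{U_I}$ satisfies the hypothesis of Lemma \ref{kernel}. It is a product over the legs, so consider one leg, with local equation $\xi$ and multiplicity $n$. Let $\mathcal I$ be the Iwahori group attached to a Borel subgroup between $T$ and $P$. Put $\mathcal I_M=\mathcal I\cap LM$ and $\mathcal J=LU_Q\cdot\mathcal I_M$. Then $O=\mathcal I\xi^{n\nu}$, and $O'$ is the part of $O\times_{\Gr_G}\Gr_Q$ lying over a union of components of $\Gr_M$. So $\cK$ is $\mathcal I_M$-equivariant, hence constant along each affine cell $\mathcal I_M\xi^\zeta$. It suffices to show that $\mathcal I\xi^{n\nu}\cap\mathcal J\xi^\zeta$ has Tate compactly supported cohomology relative to the leg.

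Lifting to the affine flag variety, we reduce to the same claim for
\[
X(w,v)=\mathcal Iw\mathcal I/\mathcal I\cap\mathcal Jv\mathcal I/\mathcal I,
\]
with $w,v$ in the extended affine Weyl group. If $w$ has length $0$, this is a point or empty. Otherwise write $w=w's$, with $s$ a simple affine reflection and $w'$ shorter. Consider the $\bP^1$-fibration attached to $s$. A fibre meeting the $\mathcal J$-orbit of $v$ lies in the union of the orbits of $v$ and $vs$. Name these $v_-$ and $v_+$ so that the orbit of $v_-$ meets the fibre in one point. A point in the cell of $w$ is the same as a point in the cell of $w'$ together with a different point of its fibre. Hence $X(w,v_-)\cong X(w',v_+)$, while $X(w,v_+)$ is the union of an affine line bundle over $X(w',v_-)$ and a $\Gm$-bundle over $X(w',v_+)$. The claim follows by induction.

\emph{Step 5: conclusion.} By Lemma \ref{kernel}, we may replace $\cK$ in \eqref{unfold} by $\cS_V\otimes\tau$, with $\tau$ a representation of $\WD_{F'}^I$. We are left with
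\[
R\Gamma_c(U_I,\langle A'',T_VB\rangle\otimes\tau).
\]
The coefficients are a complex of representations of $\Gamma\times\WD_{F'}^I$ of type $\lambda+\mu$. The complement of $U_I$ is a union of Galois twisted diagonals, and each nonempty intersection of these is a power of $\Div^1_{F'}$. By (M2), the cohomology of such a power is the cohomology of a product of Weil-Deligne groups, which preserves types. Excision finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{types}}
First let $G$ be quasi-split. Let $\cD_G^\lambda\subset\cD(\Bun_G)$ be the localizing subcategory generated by the $\Eis_PA$ with $A$ cuspidal of weight $\lambda$, where $P=G$ is allowed. It is stable under tensoring with $\Qb[\Lambda]$, and under all $T_V$ by Lemma \ref{hecke}. Tensoring with a character of $\Gamma$ translates $\lambda$, and $\Eis_P$ maps $\cD_M^\lambda$ to $\cD_G^\lambda$. By Proposition \ref{geometric}, the pairing of $\cD_G^\lambda$ with $\cD_G^\mu$ has type $\lambda+\mu$.

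Call a component $\fs$ \emph{good} if there is $\chi(\fs)\in\fX$ such that $i_{b!}\rho$ and $i_{b\sharp}\rho$ lie in $\cD_G^{\chi(\fs)}$ for all $\rho\in\fs$. Suppose that $\fs$ and $\fs^\vee$ are good. Pairing them gives $\chi(\fs^\vee)=-\chi(\fs)$. By (E3) we get, for every $A\in\cD_G^\lambda$,
\begin{equation}\label{stalk}
A_{\fs}\text{ has type }\lambda-\chi(\fs),\quad\text{and hence}\quad i_{b!}A_{\fs}\in\cD_G^\lambda.
\end{equation}
The theorem therefore follows once all components are good.

We use induction on the semisimple rank. By (E1), the components on non-basic strata are good. On a basic stratum $i_{b\sharp}=i_{b!}$. A non-supercuspidal component is generated by the parabolic induction of a projective generator, so it is good by (E2). Cuspidal components are good by definition.

Let $\fs$ be a supercuspidal component on a basic stratum which is not cuspidal. By Lemma \ref{cuspidal}, $\fs^\vee$ is not cuspidal either. So $A_{\fs}\neq0$ for some proper Eisenstein series $A=\Eis_P(i_{b'!}\rho)$, with $\rho$ in a single component. By induction $A\in\cD_G^\lambda$ for some $\lambda$. The restriction of $A$ to the non-basic locus is a colimit of finite extensions of its stalks, so it lies in $\cD_G^\lambda$ by \eqref{stalk}. Hence so does the extension by zero of the restriction of $A$ to the basic locus, and so does its summand $i_{b!}A_{\fs}$. Lemma \ref{twist} now gives
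\[
i_{b!}R\otimes S\in\cD_G^\lambda,
\]
where $R$ is a projective generator of $\fs$ and $S$ is an irreducible representation of $\Gamma$. In the same way we get $i_{b!}R'\otimes S'\in\cD_G^{\lambda'}$ for $\fs^\vee$. Their pairing is a nonzero sum of shifts of $S\otimes S'$, and it has type $\lambda+\lambda'$. So $\Gamma$ acts on $S\otimes S'$ by scalars, and $S$ is a character. Thus $\fs$ is good. This proves the theorem for quasi-split groups.

If $G$ has connected centre, it is the group $J_{b_0}$ for a basic element $b_0$ of its quasi-split inner form $G^*$. Then $\Bun_G\cong\Bun_{G^*}$, compatibly with strata and Hecke operators \cite[III.4]{FS}. So the theorem holds for $G$.

In general, embed $G$ in a group $G'$ with connected centre and the same derived group, and put $T'=G'/G$. Let $\chi'$ be a function as in the theorem for $G'$. Call two components of $G'$ linked if one of the complexes in the theorem is nonzero for them, and take the equivalence relation which this generates. On each class, $\chi'$ is unique up to an arbitrary constant. The smooth characters of $T'(F)$ act by twisting, compatibly with $T_V$, $i_{b!}$ and $i_{b\sharp}$. They act on components through a torsion group. The stabilizer of a class changes $\chi'$ on that class by a homomorphism to $\fX$, which must vanish. So we can choose $\chi'$ invariant under twisting.

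We have $\Bun_G=\Bun_{G'}\times_{\Bun_{T'}}*$. Pullback to $\Bun_G$ commutes with $T_V$ for $V\in\Rep\hG$. It sends $i_{b'!}\rho'$ to the sum of the $i_{b!}(\rho'|_{J_b(F)})$ over the $b$ mapping to $b'$, and likewise for $i_{b'\sharp}$, by base change for the charts. By Clifford theory for cuspidal supports (cf.~\cite{Tadic}), the components of $J_{b'}(F)$ whose restrictions meet a given component $\fs$ of $J_b(F)$ are twists of one another. Moreover, $\fs$ is generated by summands of such restrictions. Let $\chi(\fs)$ be the common value of $\chi'$ on these components. The theorem for $G$ then follows from the theorem for $G'$. \qed

\section{Proof of Theorem \ref{main}}\label{descent}
Fix $\ell$ and an embedding $\Qb\to\Ql$, and extend all scalars to $\Ql$. Put $\cA=\Ind K^b(\cM_\ell)$. By \cite{Jannsen}, the functor $\cM_\ell\to\cM_{\num}$ is full, and its kernel on each endomorphism ring is nilpotent. In particular it induces a bijection on isomorphism classes of indecomposable objects. We have two tensor functors $H_\ell$ and $H_{\num}$ from $\cM_\ell$ to vector spaces, given by $\ell$-adic cohomology and by our fibre functor on $\cM_{\num}$.

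\begin{lem}\label{factor}
The $\ell$-adic realization is isomorphic, as a symmetric monoidal functor, to the composite $\cD_{\mot}(k)\to\cA\xrightarrow{H_\ell}\cD(\Ql)$.
\end{lem}

\begin{proof}
This is the usual deduction of formality from purity; cf.~\cite{CH}. Compact motives over $k$ descend to finite fields. So the realization lifts to a symmetric monoidal functor to complexes graded by Frobenius weights. By Deligne's theorem, a Chow motive goes to a complex whose part of weight $i$ lies in degree $i$. Mapping spaces between such graded complexes are discrete. Hence the two functors agree on the $\infty$-category of Chow motives. This determines them, by \cite{Sosnilo, Aoki}.
\end{proof}

Let $\cM^\lambda\subset\cM_\ell$ be the full subcategory of motives whose numerical realization has type $\lambda$.

\begin{lem}\label{faithful}
The functor $\cM^\lambda\to\cM_{\num}$ is fully faithful.
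\end{lem}

\begin{proof}
By duality it suffices to show that a numerically trivial map $f\colon\one\to S$ with $S\in\cM^0$ is zero. The group $\cG$ acts on $H_{\num}(S)$ through a finite quotient. So the tensor powers of $S$ involve only finitely many indecomposable objects $S_1,\dots,S_r$. The map $f^{\otimes n}$ is a composite of $n$ numerically trivial maps between such tensor powers. The numerically trivial endomorphisms of $\bigoplus S_i$ form a nilpotent ideal, so $f^{\otimes n}=0$ for large $n$. Then $H_\ell(f)=0$, that is, $f=0$.
\end{proof}

Let $\cM^{\gr}=\bigoplus_\lambda\cM^\lambda$, with no morphisms between different $\lambda$. By Lemma \ref{faithful}, it is equivalent to a Tannakian subcategory of $\cM_{\num}$. It also has a tensor functor to $\cM_\ell$. The restrictions of $H_\ell$ and $H_{\num}$ are two fibre functors, over an algebraically closed field, on a countably generated Tannakian category. Therefore
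\begin{equation}\label{fibre}
H_\ell|_{\cM^{\gr}}\cong H_{\num}|_{\cM^{\gr}}
\end{equation}
as tensor functors. Put $\cA^\lambda=\Ind K^b(\cM^\lambda)\subset\cA$ and $\cA^{\gr}=\Ind K^b(\cM^{\gr})=\prod_\lambda\cA^\lambda$.

It remains to descend $\cC=\cD(\Bun_G,\cA)$ to $\cA^{\gr}$. Let $\cD(\fs)$ be the derived category of the component $\fs$, and take $\chi$ as in Theorem \ref{types}. Let $\cC^\lambda\subset\cC$ be the full subcategory of objects $A$ with $A_{\fs}\in\cD(\fs)\otimes\cA^{\lambda-\chi(\fs)}$ for all $\fs$.

\begin{lem}\label{nakayama}
A compact object of $\cD(\fs)\otimes\cA$ whose numerical realization has type $\lambda$ lies in $\cD(\fs)\otimes\cA^\lambda$.
\end{lem}

\begin{proof}
Idempotents lift along nilpotent ideals. So the object is represented by a bounded complex whose terms are finite sums $\bigoplus_SR^j_S\otimes S$, with $S\in\cM_\ell$ indecomposable and $R_S^j$ finitely generated projective in $\fs$. Modulo numerical equivalence it becomes a direct sum of complexes $R_S^\bullet\otimes S$. If $S\notin\cM^\lambda$, then $R_S^\bullet$ is acyclic, hence contractible. A component of the differential which is numerically invertible is invertible. We can therefore cancel all terms with $S\notin\cM^\lambda$ without changing the homotopy type.
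\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a finitely generated projective generator $R_{\fs}$ of each component, and put $R_{\fs}^\sharp=i_{b\sharp}R_{\fs}\in\cC$. The objects $T_VR_{\fs}^\sharp$ are compact, so they have compact stalks. Apply Theorem \ref{types} first to $i_{b\sharp}R_{\fs}$ and then to its stalks. We find that the numerical realization of $(T_VR^\sharp_{\fs})_{\fs'}$ has type $\chi(\fs)-\chi(\fs')$. By Lemma \ref{nakayama},
\[
T_VR_{\fs}^\sharp\in\cC^{\chi(\fs)}\qquad\text{for all }V\in\Rep\hG.
\]
In particular, the compact objects $R_{\fs}^\sharp\otimes S$ with $S\in\cM^{\lambda-\chi(\fs)}$ lie in $\cC^\lambda$. They detect the vanishing of stalks there, so they generate $\cC^\lambda$. Hence each $T_V$ preserves $\cC^\lambda$.

Put $\cC^{\gr}=\prod_\lambda\cC^\lambda$. This is a module over $\cA^{\gr}$, and taking direct sums gives a functor
\begin{equation}\label{basechange}
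\cC^{\gr}\otimes_{\cA^{\gr}}\cA\to\cC.
\end{equation}
Both sides are generated over $\cA$ by the compact objects $R_{\fs}^\sharp$, placed in degree $\chi(\fs)$ on the left. In $\cC$, the $\cA$-valued Hom from $R_{\fs}^\sharp$ to $R_{\fs'}^\sharp$ is $R\Hom(R_{\fs},(R_{\fs'}^\sharp)_{\fs})$. This object lies in $\cA^{\chi(\fs')-\chi(\fs)}$, so it is also the $\cA^{\gr}$-valued Hom in $\cC^{\gr}$. As $\cA^{\gr}$ is rigid, Homs out of compact objects commute with base change. Thus \eqref{basechange} is an equivalence.

The same construction on a single stratum gives the module $\cD(J_b(F))\otimes\cA^{\gr}$, with the grading on $\fs$ translated by $\chi(\fs)$. So $i_{b!}$ and $i_b^*$ descend to $\cA^{\gr}$. An object of $\cC\otimes\cD(\Rep\WD_E^I)$ lies in $\cC^\lambda\otimes\cD(\Rep\WD_E^I)$ as soon as its underlying object lies in $\cC^\lambda$. These are full subcategories. Hence the Hecke operators restrict to them, with their Weil-Deligne actions and all their compatibilities, and \eqref{basechange} respects this structure.

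By (M4) and Lemma \ref{factor}, the base change of $\cC$ along $H_\ell$ is $\cD_{\lis}(\Bun_G,\Ql)$. Its base change along $H_{\num}$ is $\cD(\Bun_G,\Qb)\otimes_{\Qb}\Ql$. By \eqref{basechange}, these are the base changes of $\cC^{\gr}$ along the two functors in \eqref{fibre}. They are therefore equivalent, compatibly with all the structure above.

For the spectral action, let $\Par$ be the stack of Weil-Deligne parameters of $G$ over $\Qb$. Its base change to $\Ql$ is the stack of $\ell$-adic parameters of \cite{FS}. The Hecke operators give an $\cA$-linear action of $\Perf(\Par)$ on $\cC$, which specializes to the spectral action in each realization; see \cite[X.1]{FS} and \cite[\S6]{Sch}. On each connected component of $\Par$, the perfect complexes are generated under cones and summands by the bundles attached to $\Rep\hG$. So this action preserves each $\cC^\lambda$, and it descends in the same way.
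\end{proof}

\section{Applications}
\begin{proof}[Proof of Theorem \ref{cohomology}]
Let $r_\mu$ be the representation of $\hG\rtimes W_E$ attached to $\mu$. By \cite[IX.3]{FS}, the complex $R\Gamma_c(\Sht_{(G,b,\mu),K},\Ql)$ is
\[
i_b^*T_{r_\mu}i_{1!}\cInd_K^{G(F)}\Ql,
\]
up to a shift and a Tate twist which do not depend on $\ell$. By Theorem \ref{main}, the functor $i_b^*T_{r_\mu}i_{1!}$, with its action of $\WD_E$, is the base change of a functor over $\Qb$ which does not depend on $\ell$. For the first assertion, evaluate it on $C_c^\infty(G(F),\Qb)$; the second action of $G(F)$ is carried along by functoriality. For the second assertion, evaluate it on $\cInd_K^{G(F)}\Qb$. The result is compact, so its Ext groups into $\rho$ commute with extension of scalars.
\end{proof}

The same proof applies to shtukas with several legs, and to modifications between two arbitrary elements of $B(G)$.

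\begin{proof}[Proof of Corollary \ref{conjecture}]
Letting $\Perf(\Par)$ act on the Whittaker sheaf $i_{1!}\cInd_{U(F)}^{G(F)}\psi$ defines a colimit preserving functor from quasi-coherent sheaves on $\Par$ to $\cD_{\lis}(\Bun_G,\Ql)$. The conjecture says that its right adjoint identifies the compact objects with the bounded coherent complexes of quasicompact support. By Theorem \ref{main}, this functor is the base change of a functor over $\Qb$ which does not depend on $\ell$. Given two primes and two embeddings of $\Qb$, choose an isomorphism of fields $\Ql\cong\Qb_{\ell'}$ over $\Qb$. It carries one statement of the conjecture to the other.
\end{proof}

\end{document}
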